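\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lea}{\lessapprox}
\newcommand{\nt}[1]{\lVert#1\rVert_{\TT}}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\meas}{meas}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
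\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Cubic surfaces failing the Hasse principle]
{All but $A^{18.8+\varepsilon}$ cubic surfaces of height $A$ satisfy the Hasse principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the proportion of cubic surfaces over $\QQ$ of height at most $A$ which fail the Hasse principle is $O_\eps(A^{-6/5+\eps})$. This improves a logarithmic saving of Browning and Zanoli. It is also stronger than the bound $O(1/A)$ which their work gives if the Brauer--Manin obstruction is assumed to be the only one. We deduce that the proportion of cubic surfaces with a rational point tends to its limit at the same rate.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A cubic surface over $\QQ$ may be soluble in every completion and still have no rational point. Such surfaces are expected to be very rare. Poonen and Voloch \cite{PV} conjectured that failures of the Hasse principle have density zero in each family of Fano hypersurfaces. Browning, Le Boudec and Sawin \cite{BLS} proved this for all families other than cubic surfaces, and Browning and Zanoli \cite{BZ} have now treated that case. This paper concerns the size of the exceptional set.

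We order surfaces as in \cite{BZ}. The height of a cubic surface $V\subset\PP^3$ is the Euclidean norm of a primitive vector in $\ZZ^{20}$ of coefficients of its equation. Let $\VV(A)$ be the set of surfaces of height at most $A$, so that $\#\VV(A)\asymp A^{20}$. Let $\VV^{\loc}(A)$ be the subset of everywhere locally soluble ones, and put
\[
\varrho(A)=\frac{\#\{V\in\VV(A):V(\QQ)\ne\emptyset\}}{\#\VV(A)},\qquad
\varrho^{\loc}=\lim_{A\to\infty}\frac{\#\VV^{\loc}(A)}{\#\VV(A)}.
\]
The limit exists by \cite{PV}, and Beneish and Keyes \cite{BK} found that $\varrho^{\loc}\approx0.999927$. The main theorem of \cite{BZ} is that $\varrho(A)\to\varrho^{\loc}$. Its proof shows that a proportion $O((\log A)^{-1/144})$ of $\VV(A)$ fails the Hasse principle. We prove the following.

\begin{theorem}\label{thm:main}
For every $\eps>0$ we have
\[
\varrho(A)=\varrho^{\loc}+O_\eps(A^{-6/5+\eps}).
\]
Moreover, only $O_\eps(A^{94/5+\eps})$ surfaces in $\VV(A)$ fail the Hasse principle.
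\end{theorem}

The point of the exponent $6/5$ is that it exceeds $1$. Colliot-Th\'el\`ene and Sansuc \cite{CTS} conjecture that every failure is due to the Brauer--Manin obstruction. Using estimates for thin sets, Browning and Zanoli \cite[Theorem~1.3]{BZ} show that this obstruction occurs for $O(A^{19})$ surfaces in $\VV(A)$; see also O'Dorney \cite{OD}. Theorem~\ref{thm:main} is thus unconditionally stronger than what their bound gives under the conjecture. It also sharpens that bound.

\begin{corollary}
The proportion of $\VV^{\loc}(A)$ with a Brauer--Manin obstruction to the Hasse principle is $O_\eps(A^{-6/5+\eps})$.
\end{corollary}

The points that we find have controlled height. Let $\mathfrak M(V)$ be the least Euclidean norm of a non-zero integral zero of the equation of $V$, with $\mathfrak M(V)=\infty$ if there is none.

\begin{theorem}\label{thm:height}
For every $\eps>0$ we have
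\[
\#\{V\in\VV^{\loc}(A):\mathfrak M(V)>A^{11/5+\eps}\}\ll_\eps A^{94/5+\eps}.
\]
\end{theorem}

We do not expect $6/5$ to be optimal. The cubic forms vanishing at two typical points of height $B$ form a lattice of rank $18$ and determinant about $B^6$. The natural limit of a second moment argument is therefore $B=A^3$, which would give the exponent $2$. We have not been able to reach it.

\subsection*{Outline of the argument}
Following Br\"udern and Dietmann \cite{BD} and \cite{BLS,BZ}, we estimate a mean square over the coefficients. A typical surface should have about $B/A$ points of height $B$, so we need $B=A^{11/5}$. In \cite[Lemma~2.1]{BZ}, short cubic forms through two points are built as products of linear forms. This construction cannot pass $B=A^{3/2}$.

We work on the Fourier side instead. Each point $x$ determines a circle $\{\alpha x^3\}$ in a torus of dimension $20$, and the variance is governed by the near intersections of these circles. We borrow from \cite{BZ} and Zanoli \cite{Z} the idea of keeping only good points. We then group the good points along rational lines of height $B^{2/3}$, much as Heath-Brown \cite{HB} groups points along planes. The circles belonging to one line are almost disjoint, by Lemma~\ref{lem:gap}. So it suffices to count how often a circle passes near the four-dimensional torus attached to a line. This leads to bilinear equations, which are studied in Section~\ref{sec:aux}. The variance is estimated in Section~\ref{sec:moment}.

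There are two further difficulties. First, the singular series has length greater than $A$. In Section~\ref{sec:series} we treat the primes up to $A$ by high moments, and those between $A$ and $A^{6/5}$ by a one-sided bound for the number of points modulo $p$. Second, too many surfaces are badly degenerate at some place for us to discard them. In Section~\ref{sec:proofs} we apply the variance estimate to them inside small boxes and congruence classes.

\subsection*{Notation}
The parameter $A$ is large, and $X\lea Y$ means that $X\ll_\eps A^\eps Y$ for every $\eps>0$. We write $e(t)=e^{2\pi it}$ and $\TT=\RR/\ZZ$. The maximum norm is $|\cdot|$, the distance to the nearest integral point is $\nt{\cdot}$, and $q\sim R$ means $R\le q<2R$. A congruence with no stated modulus is taken modulo $1$.

Cubic forms are identified with their coefficient vectors. They are paired with symmetric tensors $\theta=(\theta_{ijk})\in\RR^{20}$ so that $f\cdot x^3=f(x)$, where $x^3=(x_ix_jx_k)$. Quadratic forms are paired with symmetric matrices in the same way. For $w\in\ZZ^4$, the contraction $\theta(w)$ is the matrix $(\sum_k\theta_{ijk}w_k)$. Thus $x^3(w)=(w\cdot x)x^2$.

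\section{Good points and their lines}\label{sec:points}

Put $Z=A^{1/15}$ and
\[
T=Z^4,\qquad M=Z^7,\qquad K=Z^{11},\qquad Q=Z^{18},\qquad B=Z^{33}.
\]
Then $B=K^3$, $T=A/K$, $M=K^2/A$ and $Q=B/A$. We shall use four standard facts.
\begin{enumerate}
\item[(F1)] A lattice with successive minima $\lambda_i$ has $O(\prod_i(1+u/\lambda_i))$ points in any ball of radius $u$.
\item[(F2)] Let $m<n$. There are $O(u^{mr}\Delta^{n-m})$ integral $m\times n$ matrices of rank $r$ and size $O(u)$ whose saturated row lattice has determinant at most $\Delta$. With no condition on the determinant there are $O(u^{nr})$. This follows from (F1) and the bound $O(\Delta^n)$ of Schmidt \cite{Sch} for the number of such lattices.
\item[(F3)] Let $G$ be an integral quadratic form in $k$ variables with $|G|\le A^{O(1)}$. The equation $G=n$ has $\lea B^{k-2}$ solutions of size $O(B)$ if $G$ has rank at least $3$, or if it has rank $2$ and $n\ne0$. This follows from the divisor bound for binary forms on fixing $k-2$ variables.
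\item[(F4)] For symmetric matrices $\eta$, the indicator function of $\nt{\eta}\ll1/T$ is bounded by a constant times $T^{-10}\sum_{|G|\le T}c_Ge(G\cdot\eta)$, with $0\le c_G\le1$. Here $G$ runs over integral quadratic forms, and one takes a product of Fej\'er kernels.
\end{enumerate}

Let $P\in[B,2B]$ be prime. There are $P^2+P+1$ lattices $\Lambda\subset\ZZ^3$ of index $P$, and a vector outside $P\ZZ^3$ lies in $P+1$ of them. For a small constant $c>0$, at least half of them therefore have no non-zero vector of norm below $cK$. We call these lattices \emph{balanced}. A \emph{balanced point} is a vector
\[
x=(P,P\xi)\in\ZZ^4,\qquad \xi\in\Lambda^*\setminus\ZZ^3,\quad|\xi|\le2,
\]
where $\Lambda^*$ is the dual of a balanced lattice. Such an $x$ is primitive and determines $\Lambda$.

Omitting the first coordinate identifies $\Lambda_x=\{v\in\ZZ^4:v\cdot x=0\}$ with $\Lambda$. So all three minima of $\Lambda_x$ have order $K$, and
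\begin{equation}\label{eq:inj}
w\mapsto w\cdot x\text{ is $O(1)$-to-one on }\{w\in\ZZ^4:|w|\ll K\}.
\end{equation}
Fix a basis $v_1,v_2,v_3$ of $\Lambda_x$ of size $O(K)$, and let $\sV_x$ be the matrix with these rows. We say that $x$ is \emph{good} if
\begin{enumerate}
\item[(a)] no integral quadratic form $G$ with $0<|G|\le T$ vanishes at $x$, and
\item[(b)] after relabelling the $v_i$, the lattice $\sL_x=\{z\in\ZZ^4:v_1\cdot z=v_2\cdot z=0\}$ has no vector with $0<|z|\le Z^8$.
\end{enumerate}
Let $\cX$ be the set of good points.

\begin{lemma}\label{lem:good}
The number of balanced points that are not good is $\lea B^4/Q$.
\end{lemma}

\begin{proof}
A form violating (a) has no rational linear factor, since $\Lambda_x$ has no non-zero vector of size $O(T)$. So it has rank at least $3$, or else its rational zeros lie on a line. By (F3), condition (a) fails for $\lea T^{10}B^2=Z^{106}$ points.

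Suppose that (b) fails. Then for each $i$ there is a non-zero $z_i$ with $|z_i|\le Z^8$ which is orthogonal to $v_j$ for $j\ne i$. The integer $m_i=v_i\cdot z_i$ is $O(Z^{19})$, and it is non-zero because $z_i$ is shorter than $x$. The form $X_0$ vanishes at $x$ modulo $P$, so $X_0\equiv\sum t_iv_i\bmod P$ for some $t\in\FF_P^3$. Evaluating at $z_i$ shows that $t_im_i$ is congruent to an integer of size at most $Z^8$. Hence each $t_i$ takes $O(Z^{27})$ values.

The columns $u_0,\dots,u_3$ of $\sV_x$ satisfy $t\cdot u_0\equiv1$ and $t\cdot u_k\equiv0\bmod P$ for $k\ge1$. The last three are independent. So the lattice $t\cdot u\equiv0\bmod P$ has all minima of order $K$, and $(P,t)$ determines $\sV_x$ in $O(1)$ ways. This gives $O(BZ^{81})=O(B^4/Q)$ points.
\end{proof}

By a \emph{line} we now mean a lattice $\sL=\sL_y$ with $y\in\cX$. For each line, fix a basis $w_1,w_2$ of size $O(K)$ of the orthogonal lattice. For $\theta\in\TT^{20}$, let $m(\theta)$ be the number of lines $\sL$ such that $\theta$ lies within $1/A$ of the image of $\operatorname{Sym}^3(\sL\otimes\RR)$. For such a line, contracting the error with $w_1$ and $w_2$ gives real symmetric matrices $\Xi_1,\Xi_2$ with
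\begin{equation}\label{eq:Xi}
\Xi_j\equiv\theta(w_j),\qquad|\Xi_j|\ll1/T,\qquad\Xi_1w_2=\Xi_2w_1.
\end{equation}
For $\alpha\in\TT$ put $\fh(\alpha)=\min_{q\ge1}(q+AB^3\nt{q\alpha})$. Since $K^8=o(AB^3)$, all $q$ with $q+AB^3\nt{q\alpha}\ll K^4$ give the same rational approximation to $\alpha$.

\begin{lemma}\label{lem:gap}
For any line $\sL$, any $\theta\in\TT^{20}$ and any $H\ge1$, we have
\[
\sum_{y\in\cX,\ \sL_y=\sL}\meas\{\alpha\in\TT:\fh(\alpha)\ge H,\ \nt{\alpha y^3-\theta}\le1/A\}\ll\frac{1+K^4/H}{AB^3}.
\]
\end{lemma}

\begin{proof}
Let $(y_0,\alpha_0)$ and $(y,\alpha)$ be solutions, and choose $E\equiv\alpha_0y_0^3-\alpha y^3$ with $|E|\le2/A$. Complete $w_1,w_2$ to bases of $\Lambda_{y_0}$ and $\Lambda_y$ by vectors $v_0$ and $v$ of size $O(K)$. The matrices $E(w_j)$ are integral and small, so they vanish. If $y=y_0$ then $E(v)=0$ as well, and $E$ is a multiple of $y^3$. Thus each $y$ contributes $O(1/(AB^3))$.

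Now let $y\ne y_0$. The vector $E(v)v_0$ lies in $\sL$ and has size $O(M)$, so it vanishes by (b). Hence $E(v)$ is a multiple of $y_0^2$. But $E(v)\equiv\alpha_0ny_0^2$, where $n=v\cdot y_0\ne0$. Therefore
\[
|n|\ll K^4,\qquad\nt{n\alpha_0}\ll K/(AB^2)=K^4/(AB^3).
\]
There are $O(K^4/\fh(\alpha_0))$ such $n$. By \eqref{eq:inj}, each one gives $O(1)$ choices for $v$, and so for $y$.
\end{proof}

\section{Auxiliary counting estimates}\label{sec:aux}

\subsection{Pairs of quadratic forms}
Choose integral quadratic forms $G_1,G_2$ with $|G_i|\le T$ and an integral point $x\in[B,2B]\times[-4B,4B]^3$, uniformly at random. For $R,U\ge1$, let $\mathsf P(R,U)$ be the probability that $G_1(x)$ and $G_2(x)$ are both $O(TB^2/U)$ and have a common divisor $q\sim R$.

\begin{lemma}\label{lem:quad}
We have $\mathsf P(R,U)\lea T^{-6}+T^2/(RU)$. If $U\le T^3$, we also have
\[
\mathsf P(R,U)\lea T^{-6}+\min\{1,T/R\}^{1/2}U^{-2}.
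\]
\end{lemma}

\begin{proof}
Pairs which are proportional, or in which both forms have rank at most $2$, lie on a variety of codimension $6$. They contribute $O(T^{-6})$. For the other pairs we may assume that $G_1$ has rank at least $3$.

Choose a primitive vector $u\ll1$ with $a=G_1(u)\ne0$, and split the points $x$ into $O(B^3)$ progressions $x_*+tu$. Regard $G_1,G_2$ as polynomials in $t$. The discriminant $\Delta$ of $G_1$ is a ternary quadratic form in $x_*$ of rank at least $2$, and the resultant of $G_1,G_2$ is a non-zero form. Progressions on which either vanishes contribute $O(1/B)$. On any other progression $q$ divides the resultant, and so takes $\lea1$ values.

Write $\Delta=d^2n$ with $n$ squarefree. Suppose that $p^k\mid G_1(t)$, and let $\gamma$ be the root of $G_1$ which is $p$-adically nearest to $t$. Then $v_p(t-\gamma)$ is at least $k-v_p(\Delta)/2$, and at least $(k-v_p(a))/2$. So the solutions of $q\mid G_1(t)$ fall into $\lea1$ sets, each with gaps at least $\max\{q/d,\sqrt{q/|a|}\}$.

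The size condition on $G_1$ confines $t$ to two intervals of length $O(TB^2U^{-1}|\Delta|^{-1/2})$. Hence there are $\lea1+TB^2(RU)^{-1}|n|^{-1/2}$ values of $t$. By (F3), the sum of $|n|^{-1/2}$ over the progressions is
\[
\lea B\sum_{d^2|n|\ll T^2B^2}|n|^{-1/2}\lea TB^2.
\]
The first bound follows.

The second estimate for the gaps gives $\mathsf P(R,U)\lea T^{-6}+\min\{1,T/R\}^{1/2}\mathsf P_\infty$. Here $\mathsf P_\infty$ is the probability that both size conditions hold for a random real $x$ in a slightly larger box. Fix the coefficients of the monomials not divisible by $X_0$ and take differences. We find that $\mathsf P_\infty$ is bounded by a constant times the probability that two integral linear forms $L_1,L_2$ of size at most $2T$ are both $O(TB/U)$ at $x$. By (F2), this is
\[
\ll T^{-8}\Big(\sum_{L_1\wedge L_2\ne0}\frac{T^2}{U^2|L_1\wedge L_2|}+T^4\cdot\frac TU+1\Big)\ll U^{-2}.\qedhere
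\]
\end{proof}

\subsection{A bilinear system}
For $x\in\cX$, let $\mathcal C_x$ be the set of matrices $\sV_x\Xi$, where $\Xi$ is symmetric, $|\Xi|\ll1/T$ and $\Xi\equiv\gamma x^2$ for some real $\gamma$. Each $C\in\mathcal C_x$ is an integral $3\times4$ matrix of size $O(M)$ such that $C\sV_x^{\mathsf T}$ is symmetric. It determines $\Xi$ modulo $\RR x^2$. Distinct $C$ give disjoint intervals of length $\gg1/(TB^2)$ on which $\nt{\gamma x^2}\ll1/T$. By (F4) and (a), these intervals have total length $O(T^{-10})$. Hence
\begin{equation}\label{eq:Cx}
\#\mathcal C_x\ll B^2T^{-9}=Z^{30}.
\end{equation}

\begin{lemma}\label{lem:bilinear}
The equation $C_1w_2=C_2w_1$ has $O(Z^{238})$ solutions $(x,C_1,C_2,w_1,w_2)$ with $x\in\cX$, $C_j\in\mathcal C_x$, $w_j\in\ZZ^4$ and $|w_j|\ll K$.
\end{lemma}

\begin{proof}
Let $D=(C_1\mid C_2)$, a $3\times8$ matrix. Let $r_1$ be its rank and $\Delta$ the determinant of its saturated row lattice. Let $r_2$ be the dimension of the span of the six rows of $C_1,C_2$, and $r_3$ the dimension of the span of $C_1,C_2$. By (F1), the number $n(D)$ of pairs $(w_1,w_2)$ satisfies
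\[
n(D)\ll K^{7-r_1}+K^{8-r_1}/\Delta.
\]
If $r_1=3$ and $\Delta\ge Z^9$, then \eqref{eq:Cx} gives a contribution $O(B^4Z^{60}Z^{46})=O(Z^{238})$. In every other case we choose $D$ first. The symmetry of $C_1\sV^{\mathsf T}$ and $C_2\sV^{\mathsf T}$ is a system of six linear equations for $\sV=\sV_x$. If it has rank $k$, there are $O(K^{12-k})$ choices for $x$.

Suppose that $r_1=3$, $r_3=2$ and $\Delta<Z^9$. A relation among the six equations is a pair $\alpha_1,\alpha_2\in\QQ^3$ with $\alpha_1\times\gamma_{1l}+\alpha_2\times\gamma_{2l}=0$ for all $l$, where $\gamma_{jl}$ is the $l$th column of $C_j$. If $\alpha_1,\alpha_2$ were independent, all columns would lie in their span. So every relation has the form $\alpha_j=b_j\alpha$, with the columns of $b_1C_1+b_2C_2$ parallel to $\alpha$. A two-dimensional space of such relations has $\alpha$ fixed or $(b_1,b_2)$ fixed. This would force $r_1\le1$ or $r_3\le1$. Hence $k\ge5$. By (F2) we have $\sum_Dn(D)\ll M^9K^5Z^{36}=Z^{154}$, so the contribution is $O(Z^{231})$.

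Suppose that $r_1=2$, and let $b\in\ZZ^3$ be primitive with $bD=0$. Use a basis of $\ZZ^3$ containing $b$. The system then says that $b\sV$ is orthogonal to all rows of $C_1,C_2$, and it imposes $r_3$ independent conditions on the other two rows of $\sV$. So $k=r_2+r_3$. The vector $b\sV$ is primitive, whence $r_2\le3$. If $r_2=3$, then $r_3=2$ and $b\sV$ is determined up to sign, which leaves $O(K^6)$ choices for $x$. Splitting at $\Delta=K$ in (F2) gives $\sum_Dn(D)\ll M^{16}K^5+M^6K^{10}\ll Z^{167}$. The contribution is $O(Z^{233})$.

If $r_1=1$ the same reasoning gives $k=2r_2$, and if $(r_1,r_3)=(3,1)$ then $k=3$. The remaining cases are listed below. We count $D$ by applying (F2) to one of its three matrix arrangements. When $(r_1,r_3)=(2,1)$ we write $C_j=b_jC$ and apply it to $C$.
\[
\begin{array}{l|ccc|c}
&D&x&(w_1,w_2)&\text{total}\\\hline
r_1=3,\ r_3=1&M^{12}&K^9&K^5&Z^{238}\\
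r_1=r_2=r_3=2&M^{12}&K^8&K^6&Z^{238}\\
r_1=2,\ \min\{r_2,r_3\}=1&M^8&K^{10}&K^6&Z^{232}\\
r_1=1,\ r_2=2&M^8&K^8&K^7&Z^{221}\\
r_1=r_2=1&M^6&K^{10}&K^7&Z^{229}\\
D=0&1&K^{12}&K^8&Z^{220}
\end{array}
\]
This completes the proof.
\end{proof}

\subsection{Rational frequencies}
Let $\Theta_q\subset\TT^{20}$ be the set of points $a(1,\xi)^3/q$ with $a\in(\ZZ/q\ZZ)^\times$ and $\xi\in(\ZZ/q\ZZ)^3$. Such a point determines $q$, $a$ and $\xi$.

\begin{lemma}\label{lem:rational}
Let $3\le L\le A$, let $R,R'\ge1$, and suppose that $Y=RR'\le L^6$. The number of pairs $(\vartheta,\vartheta')\in\Theta_q\times\Theta_{q'}$ with $q\le R$, $q'\le R'$ and $0<\nt{\vartheta-\vartheta'}\le1/L$ is
\[
\lea Y^3(Y^2L^{-10}+L^{-2}).
\]
\end{lemma}

\begin{proof}
Write $\vartheta=a(1,x_1,x_2,x_3)^3/q$ and $\vartheta'=a'(1,y_1,y_2,y_3)^3/q'$. For each $i$ there are unique numbers
\[
b_l\equiv ax_i^l/q-a'y_i^l/q',\qquad|b_l|\le1/L\qquad(0\le l\le3).
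\]
Let $\mathsf H_i$ be the matrix with rows $(b_0,b_1,b_2)$ and $(b_1,b_2,b_3)$.

\emph{Case 1: some $\mathsf H_i$ has rank $2$.} We may take $i=1$, and we write $x,y$ for $x_1,y_1$. Put $d=\gcd(q,q',(x-y)^2)$ and $n=qq'/d$. The entries of $\mathsf H_1$ lie in $n^{-1}\ZZ$. So do its $2\times2$ minors, because their terms with denominator $qq'$ have numerator divisible by $(x-y)^2$. Thus $c=n(b_0,\dots,b_3)$ is integral and $n$ divides the minors formed from $c$. As $d\mid n$, the vector $c$ determines $n,d,q,q'$ in $\lea1$ ways. Also the primitive vector $k$ spanning the kernel of $\mathsf H_1$ satisfies $|k|\ll n/L^2$.

We claim that there are then $\lea d^2$ choices for $(a,x,a',y)$. By the Chinese remainder theorem we may suppose that $q'\mid q$ are powers of $p$. If $d=q'$, it suffices to note that $(a',y)$ determines $(a,x)$. Otherwise $d=p^{2j}$ with $j=v_p(x-y)$. We know $ag(x)/q-a'g(y)/q'$ modulo $1$ for every $g\in\ZZ[t]$ of degree at most $3$. Let $(x^*,y^*)$ come from a fixed solution. Taking $g=(t-x^*)(t-y^*)(t-x)$ shows that $q'/p^j$ divides $(y-x^*)(y-y^*)$. One of these factors has valuation at most $j$, so there are at most $2p^{2j}$ choices for $y$. Taking $g=t-y$ and $g=(t-y)^2$ now determines $x$ and $a$ modulo $q/p^j$. Finally $a$ determines $a'$, and the claim follows.

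Next consider the homomorphism
\[
\ZZ/q\ZZ\times\ZZ/q'\ZZ\to\TT^3,\qquad(u,v)\mapsto au(1,x,x^2)/q-a'v(1,y,y^2)/q'.
\]
Let its kernel have order $N$. Its image is $\Gamma/\ZZ^3$ for a lattice $\Gamma$ of determinant $N/(qq')$. The pairs $(x_2,y_2)$ and $(x_3,y_3)$ map to points of $\Gamma$ of size at most $1/L$. The rows of $\mathsf H_1$ are two independent points of this kind. Hence these points either span $\RR^3$ or span the plane $k^\perp$, and $\det(\Gamma\cap k^\perp)\ge|k|\det\Gamma$. By (F1), each of the two pairs can be chosen in
\[
O(YL^{-3}+YL^{-2}|k|^{-1})
\]
ways.

It remains to count $c$. Suppose that $d\sim E$ and $|k|\sim\kappa$. Then $|c|\le H=Y/(EL)$ and $\kappa\ll H/L$. For given $k$, the vector $c$ is orthogonal to $(k,0)$ and $(0,k)$. It therefore lies in a lattice of rank $2$ and determinant $\asymp\kappa^2$, which has $O(1+u^2/\kappa^2)$ primitive vectors of size at most $u$. Writing $c$ as $j$ times a primitive vector, we find that the number of $c$ is
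\[
\ll\sum_{j\ge1}\big((H/j)^2\kappa+\min\{\kappa^3,(H/j)^4\}\big)\ll H^2\kappa+H\kappa^{9/4}\ll H^2\kappa,
\]
since $H\le L^5$. So Case 1 contributes $\lea Y^5L^{-10}+Y^4L^{-6}$, which is satisfactory.

\emph{Case 2: every $\mathsf H_i$ has rank at most $1$.} The number $b_0$ is the same for all $i$. If $b_0=0$ then $b_1=0$ for every $i$, and $\vartheta=\vartheta'$. So $b_0\ne0$. Put $g=\gcd(q,q')$, $H=Y/(gL)$ and $n_0=b_0qq'/g$. Then $n_0$ is an integer with $0<|n_0|\le H$. Given $g$ and $n_0$, there are at most $Y/g^2$ choices for $(q,q')$, and then at most $g$ choices for $(a,a')$.

For each $i$ we have $b_l=b_0z^l$, with $z=v/u$ in lowest terms. Here $u^3\mid n_0$ and $|v|^3\le H$, so there are $\lea H^{1/3}$ choices for $z$. Two pairs $(x_i,y_i)$ with the same $b_1$ differ by $(j\bar aq/g,j\bar a'q'/g)$ for some $j$ modulo $g$, where bars denote inverses. They have the same $b_2$ only if $j$ satisfies a quadratic congruence modulo $g$ whose leading coefficient is a unit times $n_0$. This leaves $\lea(g\gcd(n_0,g))^{1/2}$ pairs. Case 2 therefore contributes
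\[
\lea\sum_{g\le Y}\frac Yg\,Hg^{3/2}\sum_{0<|n_0|\le H}\gcd(n_0,g)^{3/2}\lea\sum_{g\le Y}YgH^2\lea\frac{Y^3}{L^2}.\qedhere
\]
\end{proof}

\section{The moment calculation}\label{sec:moment}

Let $R$ and $U$ be powers of $2$ with $RU\le c_1K^4$, where $c_1>0$ is a small constant. Let $\mathfrak N_P(R,U)\subset\TT$ be the set of
\begin{equation}\label{eq:arcs}
\alpha=\frac aq+\frac\beta{AP^3},\qquad q\sim R,\quad\gcd(a,q)=1,\quad1+|\beta|\sim U.
\end{equation}
For fixed $P$ these sets are disjoint. We have $\fh(\alpha)\asymp RU$ on $\mathfrak N_P(R,U)$, and $\fh(\alpha)\gg K^4$ outside their union. We call $(R,U)$ \emph{major} if $RU^2\le B/2$ and $U\le Z^9$. In sums over $x\in\cX$, the letter $P$ denotes the first coordinate of $x$.

\subsection{Lines near a circle}

\begin{lemma}\label{lem:mean}
We have
\[
B^{-4}\sum_{x\in\cX}\int_\TT m(\alpha x^3)\,d\alpha\lea1.
\]
\end{lemma}

\begin{proof}
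We sum over $x$ and $\sL$ the measure of the set of $\alpha$ for which \eqref{eq:Xi} holds with $\theta=\alpha x^3$. Each $x$ lies in $O(1)$ lines, and these contribute $O(1)$. For the other lines write $(w_1\cdot x,w_2\cdot x)=d(s,t)$, with $s,t$ coprime and $\max\{|s|,|t|\}\sim S\ll K^4$. By \eqref{eq:inj}, each triple $(x,s,t)$ comes from $O(K^4/S)$ lines. The substitution $\gamma=d\alpha$ preserves measure, and
\[
\Xi_1\equiv s\gamma x^2,\qquad\Xi_2\equiv t\gamma x^2.
\]
The matrices $C_j=\sV_x\Xi_j$ lie in $\mathcal C_x$ and satisfy $C_1w_2=C_2w_1$. They determine $s\gamma$ and $t\gamma$ modulo $1$ up to $O(1/(TB^2))$. Since $S=o(TB^2)$, they confine $\gamma$ to a set of measure
\begin{equation}\label{eq:piece}
O(1/(TB^2S))=O(Z^{-70}/S).
\end{equation}

\emph{Large $S$.} If $S\ge Z^{36}$, then Lemma~\ref{lem:bilinear} and \eqref{eq:piece} bound the contribution by $O(B^{-4}Z^{238-106})=O(1)$.

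\emph{Small $S$.} Let $S\le c_2T$, with $c_2$ small. The integral matrix $t\Xi_1-s\Xi_2$ must vanish. So $\Xi_1=s\Xi$ and $\Xi_2=t\Xi$, where $\Xi\equiv\gamma x^2$. Moreover $\Xi w_0=0$ for the non-zero vector $w_0=sw_2-tw_1\in\Lambda_x$. Choose two rows $v,v'$ of $\sV_x$ so that $v,v',w_0$ are independent. Then $C_1$ and $C_2$ are determined by the integral vectors $\Xi v$ and $\Xi v'$, which have size $O(M)$.

The first of these lies in $\ZZ^4\cap w_0^\perp$, a lattice of determinant $\gg K\ge M$. This gives $O(M^2)$ choices. As $v\cdot\Xi v'=v'\cdot\Xi v$, the second lies in a fixed coset of $\ZZ^4\cap\{w_0,v\}^\perp$. That lattice has determinant $\gg K^2$, which gives $O(M)$ choices. The contribution is $O(S^2\cdot K^4S^{-1}\cdot M^3\cdot Z^{-70}S^{-1})=O(1)$.

\emph{Intermediate $S$.} Let $c_2T<S<Z^{36}$. We ignore the last condition in \eqref{eq:Xi} and apply (F4) twice. The contribution is $O(K^4\mathsf N/S)$, where
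\[
\mathsf N=B^{-4}T^{-20}\,\#\{(x,G_1,G_2,s,t):x\in\cX,\ |G_i|\le T,\ sG_1(x)+tG_2(x)=0\}.
\]
We must show that $\mathsf N\lea S/K^4$. For each $(s,t)$, the form $G=sG_1+tG_2$ vanishes identically for $O(1)$ pairs $(G_1,G_2)$. These contribute $O(S^2T^{-20})=O(S/K^4)$. Assume now that $G\ne0$.

Let $S\le K^2$. If $G$ has rank at least $3$, it has $\lea B^2$ zeros in $\cX$. Otherwise its rational zeros lie on a rational line or on two rational planes. A rational plane meeting $\cX$ has height $\gg K$, so there are then $O(B^3/K)$ zeros in $\cX$. If $G_1$ or $G_2$ has rank at least $3$, this second case arises for $O(1)$ pairs $(s,t)$. The remaining $(G_1,G_2)$ form a proportion $O(T^{-6})$. Hence
\[
\mathsf N\lea S^2B^{-2}+K^{-4}(1+S^2T^{-6})\ll S/K^4.
\]

Let $S>K^2$. By (a) we have $(G_1(x),G_2(x))=\pm q(t,-s)$ with $q\ge1$, which determines $(s,t)$ up to sign. When $q\sim R$ we apply Lemma~\ref{lem:quad} with $U\asymp TB^2/(RS)$. This gives $\mathsf N\lea T^{-6}+TS/B^2\ll S/K^4$.
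\end{proof}

Near rational numbers we need a better bound, in order to absorb the factor $K^4/H$ in Lemma~\ref{lem:gap}.

\begin{lemma}\label{lem:near}
If $(R,U)$ is not major, then
\[
B^{-4}\sum_{x\in\cX}\int_{\mathfrak N_P(R,U)}m(\alpha x^3)\,d\alpha\lea\frac{RU}{K^4}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:inj} and \eqref{eq:Xi},
\[
m(\alpha x^3)^{1/2}\ll\#\{n\ll K^4:\nt{n\alpha x^2}\ll1/T\}.
\]
We apply (F4) and sum over $n$ against a non-negative weight whose Fourier transform is supported in $[-K^{-4},K^{-4}]$. The right hand side is then
\[
\ll K^4T^{-10}\,\#\{G:|G|\le T,\ \nt{\alpha G(x)}\le K^{-4}\}.
\]
For $\alpha$ as in \eqref{eq:arcs} we have $\beta G(x)/(AP^3)\ll U/K^4$. As $c_1$ is small, every $G$ counted here satisfies $q\mid G(x)$ and $G(x)\ll TB^2/U$. If $G\ne0$ then $G(x)\ne0$, so it has $\lea1$ divisors. The arcs with a given $q$ have measure $O(RU/(AB^3))$. So the quantity in the lemma is
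\[
\lea\frac{RUK^8}{AB^3}\big(RT^{-20}+\mathsf P(R,U)\big)=\frac{RU}{K^4}\cdot Q\big(RT^{-20}+\mathsf P(R,U)\big).
\]
Clearly $RT^{-20}\le1/Q$. We check that $\mathsf P(R,U)\lea1/Q$. If $RU\ge Z^{26}$, this is the first bound of Lemma~\ref{lem:quad}. If $U>Z^9$, we use the second bound with $Z^9$ in place of $U$. Otherwise $RU^2>B/2$, so $U\gg Z^7$, and the second bound suffices since $(T/R)^{1/2}U^{-2}\ll Z^{-21}$.
\end{proof}

\subsection{The counting function}
For a balanced lattice $\Lambda$ of index $P$, give each $\xi\in\Lambda^*\setminus\ZZ^3$ with $|\xi|\le2$ the mass $1/(P-1)$. Average over the balanced $\Lambda$, and then over $P$. This defines a measure $\mu_0$ on balanced points, with atoms $\lea B^{-4}$. Let $\mu$ be its restriction to $\cX$. Each $\xi$ has a residue class modulo any integer prime to $P$. We shall compare $\mu$ with the Haar measure $\lambda$ on $[-2,2]^3\times\widehat\ZZ^3$. If $qU<B$, then $\mu_0$ and $\lambda$ both give mass
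\begin{equation}\label{eq:mass}
O((qU)^{-3})
\end{equation}
to the intersection of a class modulo $q$ with a ball of radius $O(1/U)$.

Fix a smooth function $\phi_0\ge0$ on $\RR^3$ which is supported in a small ball about $0$ and equals $1$ near $0$. A \emph{window} consists of
\begin{itemize}
\item a set $\Omega\subset\ZZ^3$ of residue classes modulo an integer $h\ge1$,
\item a function $\phi(\xi)=\phi_0((\xi-\xi_\infty)/\tau)$, where $|\xi_\infty|\le1$, $0<\tau\le1$ and $h/\tau\le A^{2/3}$, and
\item a cubic form $F_0$ over $\ZZ[1/h]$ such that $F_0(1,\xi+h\eta)\in\ZZ[\eta]$ for all $\xi\in\Omega$, and $F_0(1,\xi_\infty+\tau\eta)$ has coefficients $O(A)$.
\end{itemize}
For $F=F_0+g$ with $g\in\ZZ^{20}$, put
\begin{align*}
N(F)&=A\int P^3\phi(\xi)\mathbf 1_\Omega(\xi)\mathbf 1_{F(x)=0}\,d\mu,\\
S_q(F;\Omega)&=(qh)^{-3}\sum_{a\in(\ZZ/q\ZZ)^\times}\ \sum_{\xi\bmod qh,\ \xi\in\Omega}e(aF(1,\xi)/q),\\
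J_q(F)&=\int_{|\beta|<U_q}\int_{\RR^3}\phi(\xi)e(\beta F(1,\xi)/A)\,d\xi\,d\beta.
\end{align*}
Here $|\beta|<U_q$ is the range covered by the major pairs $(R,U)$ with $q\sim R$. Let $\psi:\ZZ_{\ge1}\to[0,1]$ equal $1$ for $q\le2Q$ and vanish for $q>A^{13/6}$. Then $U_q\gg A^{1/60}$ on the support of $\psi$. The expected value of $N(F)$ is
\[
\mathcal M(F)=\sum_q\psi(q)S_q(F;\Omega)J_q(F).
\]

For $\xi\in\Omega$ the value $F(x)$ is an integer, so $\mathbf 1_{F(x)=0}=\int_\TT e(\alpha F(x))\,d\alpha$. We divide $\TT$ into the sets $\mathfrak N_P(R,U)$ and the complement of their union. There are $\lea1$ pieces, so we may estimate their mean squares separately.

Let $\omega_0\ge0$ be an even Schwartz function which is at least $1$ on $[-1,1]$ and has Fourier transform supported in $[-1,1]$. Put $\omega(u)=\prod\omega_0(u_i)$ for $u\in\RR^{20}$. For a complex measure $\sigma$, Poisson summation gives
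\begin{equation}\label{eq:poisson}
A^{-20}\sum_g\omega(g/A)\Big|\int e(g\cdot\theta)\,d\sigma\Big|^2=\iint\sum_{c\in\ZZ^{20}}\widehat\omega\big(A(c-\theta+\theta')\big)\,d\sigma(\theta)\,d\bar\sigma(\theta').
\end{equation}
Only pairs with $\nt{\theta-\theta'}\le1/A$ contribute.

\subsection{The minor arcs}
Take a piece which is not major, and denote it by $\mathfrak n_P$. On it $\fh(\alpha)\gg H$, where $H=RU$ or $H=K^4$. The frequencies are $\theta=\alpha x^3$. In \eqref{eq:poisson} we take absolute values, group the second point according to its line, and apply Lemma~\ref{lem:gap}. The mean square is
\[
\lea\Big(\frac{AB^3}{B^4}\Big)^2\frac{K^4}{HAB^3}\sum_{x\in\cX}\int_{\mathfrak n_P}m(\alpha x^3)\,d\alpha\lea\frac1Q,
\]
by Lemmas~\ref{lem:mean} and~\ref{lem:near}.

\subsection{The major arcs}
Let $(R,U)$ be major. After replacing $aP^3$ by $a$, its contribution to $N(F)-\mathcal M(F)$ is
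\begin{equation}\label{eq:major}
\sum_{q\sim R}\sum_{a\in(\ZZ/q\ZZ)^\times}\int_{1+|\beta|\sim U}\int\phi\mathbf 1_\Omega\,e\Big(\frac{aF(1,\xi)}q\Big)e\Big(\frac{\beta F(1,\xi)}A\Big)\,d(\mu-\psi(q)\lambda)\,d\beta.
\end{equation}
The first exponential uses the class of $\xi$ modulo $qh$, and the second uses its real value. The frequencies are $\vartheta+\beta(1,\xi)^3/A$, with $\vartheta\in\Theta_q$.

We apply \eqref{eq:poisson}. Given $\vartheta,\vartheta',\beta$ and $\xi$, the first four coordinates determine $\beta'$ up to $O(1)$ and $\xi'$ up to $O(1/U)$. By \eqref{eq:mass}, each pair $(\vartheta,\vartheta')$ therefore contributes $O(R^{-6}U^{-2})$. It contributes only if $\nt{\vartheta-\vartheta'}\ll U/A$. Since $RU^3\le Z^{42}$, we may apply Lemma~\ref{lem:rational} with $L\asymp A/U$. The pairs with $\vartheta\ne\vartheta'$ contribute
\[
\lea(RU^2)^4A^{-10}+A^{-2}\ll1/Q.
\]

The pairs with $\vartheta=\vartheta'$ contribute
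\begin{equation}\label{eq:diag}
\sum_\vartheta\int_{\RR^{20}}\omega(u)\Big|\int_{1+|\beta|\sim U}I(\vartheta,\beta,u)\,d\beta\Big|^2du.
\end{equation}
Here $I$ is the integral of $\mathbf 1_\Omega(\xi)e(aF_0(1,\xi)/q)W(\xi)$ against $\mu-\psi(q)\lambda$, over the class modulo $q$ belonging to $\vartheta$, and
\[
W(\xi)=\phi(\xi)e\big(\beta(F_0/A+u)(1,\xi)\big).
\]
The expression \eqref{eq:diag} is the square of a seminorm of the measures involved. For a positive measure of total mass $\eta$ satisfying \eqref{eq:mass}, the preceding argument bounds it by $O(\eta/(RU^2))$. This is enough if $RU^2>Q$. If $RU^2\le Q$, then $\psi(q)=1$, and Lemma~\ref{lem:good} allows us to replace $\mu$ by $\mu_0$ at a cost $\lea1/Q$.

Put $n=qh$. For a class $z$ modulo $n$, Poisson summation over $z+n\Lambda^*$ and $z+n\ZZ^3$ gives
\[
I^*(z):=\int_{\xi\equiv z\bmod n}W\,d(\mu_0-\lambda)=n^{-3}\sum_{v\in\ZZ^3\setminus\{0\}}c_v\widehat W(v/n)e(v\cdot z/n),
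\]
where $c_v$ is the average of $(P\mathbf 1_{v\in\Lambda}-1)/(P-1)$. Thus $|c_v|\le1$, and $c_v\ll1/B$ for $0<|v|<B$. We may assume that $|u|\le A^\eps$. The terms with $|v|>A^{2\eps}nU/\tau$ are then negligible. The other terms have $|v|<B$, because $nU/\tau\ll QA^{2/3}$. Each class modulo $n$ contains $\lea(U/\tau)^3$ of them, and $\sum_v|\widehat W(v/n)|^2\ll n^3\tau^3$. Parseval's identity and Cauchy's inequality give
\[
\sum_{z\bmod n}|I^*(z)|^2\lea U^3/B^2.
\]
A class modulo $q$ contains $h^3$ classes modulo $n$. Hence $\sum_\vartheta|I|^2\lea R^2h^3U^3/B^2$.

The coefficient $u_0$ of $X_0^3$ enters $I$ only through the factor $e(\beta u_0)$. Applying Plancherel's theorem in $u_0$, we see that \eqref{eq:diag} is $\lea h^3(RU^2)^2/B^2$ for the measure $\mu_0-\lambda$. It is also $O(1/(RU^2))$. The smaller of these two bounds is at most $hB^{-2/3}$. We have established the following.

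\begin{proposition}\label{prop:variance}
Uniformly over all windows, we have
\[
A^{-20}\sum_{|g|\le A}|N(F_0+g)-\mathcal M(F_0+g)|^2\lea A^{-6/5}+hA^{-22/15}.
\]
\end{proposition}

\section{The singular series}\label{sec:series}

Let $\cY\subset\mathbb A^{20}_\ZZ$ be the closed set of forms which have a triple point or a singular locus of positive dimension. By the classification of cubic surfaces \cite{BW}, the variety $\cY_\QQ$ has codimension $6$, and surfaces outside it have only rational double points. We need a tail estimate.

\begin{lemma}\label{lem:tail}
For each prime power $p^k$, let $E_{p^k}\subset\ZZ^{20}$ be a union of classes modulo $p^k$, of density $\delta(p^k)$. Assume that $E_{p^{k+1}}\subset E_{p^k}$, that $E_p$ reduces into $\cY(\FF_p)$, and that $\sum p^{\kappa k}\delta(p^k)<\infty$ for some $\kappa>0$. Put $E_m=\bigcap_{p^k\|m}E_{p^k}$. If $1\le H\le A^{2/3}$, the proportion of forms with $|f|\le A$ that lie in $E_m$ for some $m>H$ is $O(H^{-\kappa}+A^{-5/3})$.
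\end{lemma}

\begin{proof}
By the Ekedahl sieve, in the form \cite[Theorem~3.3]{Bh}, the proportion of $f$ reducing into $\cY(\FF_p)$ for some $p>A^{1/3}$ is $O(A^{-5/3})$. For any other $f$ we may replace $m$ by a divisor in $(H,A]$. For such $m$ a proportion $O(\delta(m))$ of the forms lies in $E_m$, where $\delta$ is extended multiplicatively. Finally $\sum_{m>H}\delta(m)\ll H^{-\kappa}$.
\end{proof}

For an integral form $f$, put $S_q=q^{-3}\sum_{\vartheta\in\Theta_q}e(f\cdot\vartheta)$. This is multiplicative in $q$, and $p^{2k}(1+S_p+\dots+S_{p^k})$ is the number of zeros of $f(1,\xi)$ modulo $p^k$. In particular $|S_p|\le2$ if $p\nmid f$, and $|S_p|\le p$ always. We have
\begin{equation}\label{eq:frs}
S_{p^k}\ll1/p\qquad(k\ge1,\ f\bmod p\notin\cY(\FF_p)).
\end{equation}
For $k=1$ this follows from Weil's formula \cite[\S27]{Man} for the minimal resolution. For $k\ge2$ we use the theorem of Cluckers, Glazer and Hendel \cite[Theorem~A]{CGH}. It concerns a dominant morphism of finite type $\ZZ$-schemes with smooth and geometrically irreducible generic fibres. If the morphism over $\QQ$ is flat of relative dimension $d$ and its fibres have rational singularities, then the number $n_k$ of points modulo $p^k$ on any fibre satisfies $p^{-kd}n_k=p^{-d}n_1+O(1/p)$, uniformly. We apply this to the family $f(1,\xi)=0$ over the complement of $\cY$.

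A smooth cubic surface over $\FF_p$ has at least $p^2-2p+1$ points \cite[\S\S27, 31]{Man}. At most $3p+1$ of them lie on a given plane. Hence
\begin{equation}\label{eq:oneside}
S_p\ge-5/p\qquad\text{if }p\nmid\Disc(f).
\end{equation}

Put $a_p=S_p$ if $f\bmod p\notin\cY(\FF_p)$, and $a_p=0$ otherwise. Set
\[
X=A^{5/4},\qquad y=\exp((\log A)^{2/3}),\qquad\sigma=1/\log y.
\]

\begin{lemma}\label{lem:primes}
For all but $\lea A^{94/5}$ forms with $|f|\le A$, the sums
\[
\sum_{y<p\le A}a_pp^{-s}\qquad\text{and}\qquad\sum_{A^{6/5}<p\le2X}a_pp^{-s}
\]
are $O(1/\log A)$ throughout the rectangle $|\Re s|\le\sigma$, $|\Im s|\le y$.
\end{lemma}

\begin{proof}
The derivatives of these sums are $A^{o(1)}$, so it suffices to treat $A^{o(1)}$ values of $s$. Fix one of them. Let $I$ be the part of one of the two ranges that lies in $[N,2N)$, where $y\le N\le A$ or $A^{6/5}\le N\le2X$. Let $c_p$ be the real or the imaginary part of $p^{-s}$, and put $\Sigma=\sum_{p\in I}c_pa_p$. Choose an even integer $n$ with $A^{12/5}\le N^n\le A^4$. Then $n\ll(\log A)^{1/3}$. Let $\EE$ denote the average over $f$ with a fixed smooth compactly supported weight at scale $A$. Since $(\log A)^{2n}\lea1$, it is enough to prove that $\EE\Sigma^n\lea A^{-6/5}$.

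Let $\mathsf e_n$ be the $n$th elementary symmetric function of the numbers $c_pa_p$, and let $\Sigma_2\ll N^{-1+2\sigma}$ be the sum of their squares. The expansion of $n!\,\mathsf e_n$ in power sums has $n!$ terms. One is $\Sigma^n$, and each of the others is at most $|\Sigma|^{n-j}\Sigma_2^{j/2}$ in absolute value for some $j\ge2$. Separating the cases $\Sigma^2\ge2\,n!\,\Sigma_2$ and $\Sigma^2<2\,n!\,\Sigma_2$, we get
\[
\Sigma^n\le2\,n!\,\mathsf e_n+3\,n!\,(2\,n!\,\Sigma_2)^{n/2}.
\]
The last term is $\lea A^{-6/5}$. It remains to bound $\EE\mathsf e_n$.

Write $a_p=S_p-b_p$, and $b_m=\prod_{p\mid m}b_p$. The mean of $|b_p|$ over $f\bmod p$ is $O(p^{-6})$. Expanding, $\mathsf e_n$ is a sum of terms $b_mS_q$ with coefficients $\lea1$, where $mq\lea A^4$ is a product of $n$ distinct primes of $I$.

If $m\le A^{1/4}$ then $q>1$. We split $f$ into classes modulo $m$ and apply Poisson summation. A frequency $\vartheta\in\Theta_q$ is negligible unless $\nt{m\vartheta}\le A^\eps m/A$, and multiplication by $m$ permutes $\Theta_q$. We apply Lemma~\ref{lem:rational} with $R'=1$ to dyadic ranges of $q$. These terms contribute
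\[
\lea\sum_{m\le A^{1/4}}m^{-6}\big((A^4/m)^2(m/A)^{10}+(m/A)^2\big)\ll A^{-5/4}.
\]

We bound the terms with $m>A^{1/4}$ absolutely. First let $f$ be primitive. If $f\notin\cY(\QQ)$, the primes with $f\bmod p\in\cY(\FF_p)$ divide a non-zero integer of size $A^{O(1)}$. So the sum is $\lea1$, and it vanishes unless the product of these primes exceeds $A^{1/4}$. By Lemma~\ref{lem:tail} with $\kappa=5-\eps$, this happens with probability $\lea A^{-5/4}$. The event $f\in\cY(\QQ)$ has probability $O(A^{-6})$, and there the sum is $\lea A^4$. If $f$ has content $d$, these bounds for the sum are multiplied by $d$. Applying the same argument to $f/d$ gives a contribution $\lea d^{-13}A^{-5/4}$. Finally $f=0$ contributes $\lea A^{-12}$.
\end{proof}

Fix $\eps_0>0$, and let $p_0$ be large in terms of $\eps_0$. From now on implied constants may depend on $\eps_0$. For $f$ with $\Disc(f)\ne0$, call a prime $p$ \emph{special} if
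\[
p\le p_0,\qquad\text{or}\qquad v_p(\Disc(f))\ge1/\eps_0,\qquad\text{or}\qquad f\bmod p\in\cY(\FF_p).
\]
The primes of the first two kinds have product $O(A^{32\eps_0})$. Let $\psi_0:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and supported in $[0,2]$. Put
\[
\mathfrak S(f)=\sum_q\psi_0(q/X)S_q,
\]
where $q$ runs over the integers with no special prime factor.

\begin{proposition}\label{prop:series}
We have $\mathfrak S(f)\gg(\log A)^{-O(1)}$ for all but $\lea A^{94/5}$ non-singular forms with $|f|\le A$.
\end{proposition}

\begin{proof}
Assume the conclusion of Lemma~\ref{lem:primes}, and omit special primes from all sums and products. Up to a power of $3$, the discriminant is the resultant of the partial derivatives of $f$. So it lies in the ideal of $\ZZ_p[\xi]$ generated by $f(1,\xi)$ and its derivatives. Hensel's lemma then gives $S_{p^k}=0$ for $k>2v_p(\Disc(f))+1$. Let
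\[
D(s)=\prod_{p\le A}\Big(1+\sum_{k\ge1}S_{p^k}p^{-ks}\Big),\qquad\Pi(s)=\sum_{A<p\le2X}S_pp^{-s}.
\]
Each factor of $D$ has $O(1)$ terms, and terms with $k\ge2$ occur only for the $O(\log A)$ primes dividing $\Disc(f)$. By \eqref{eq:frs} we have $D(0)\gg(\log A)^{-O(1)}$. By \eqref{eq:frs} and Lemma~\ref{lem:primes}, we have $D(s)\ll(\log A)^{O(1)}$ and $\Pi(s)\ll A^{6\sigma/5}$, both on the line $\Re s=\sigma$ and in the rectangle of that lemma.

An integer $q\le2X$ has at most one prime factor above $A$. With $\widetilde\psi_0$ denoting the Mellin transform, it follows that
\[
\mathfrak S(f)=\frac1{2\pi i}\int_{(\sigma)}D(s)(1+\Pi(s))\widetilde\psi_0(s)X^s\,ds.
\]
We truncate at $|\Im s|=y$ and move the contour to $\Re s=-\sigma$. This gives
\[
\mathfrak S(f)=D(0)(1+\Pi(0))+O\big((\log A)^{O(1)}A^{-\sigma/20}\big).
\]
The error term is smaller than every negative power of $\log A$. Only $O(1)$ primes above $A$ divide $\Disc(f)$. Thus \eqref{eq:oneside} and Lemma~\ref{lem:primes} give
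\[
1+\Pi(0)\ge1-\sum_{A<p\le A^{6/5}}\frac5p-o(1)=1-5\log\frac65-o(1)>0.08.\qedhere
\]
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

The discriminant is an irreducible form of degree $32$. Browning, Heath-Brown and Salberger \cite{BHS} show that a geometrically integral projective variety of dimension $k$ and degree at least $6$ has $\lea A^k$ rational points of height at most $A$. So only $\lea A^{18}$ members of $\VV(A)$ are singular, and we may ignore them in Theorem~\ref{thm:height}.

Let $f$ be primitive, non-singular and everywhere locally soluble, with $|f|\le A$. At each place, call a zero of $f$ of norm $1$ \emph{optimal} if it maximises the norm of $\nabla f$ among such zeros. Say that $f$ is \emph{well placed} if it has an optimal zero $(1,\xi_v)$ at the real place and at every special prime.

We can reduce to well placed forms. There are $O(\log A/\log\log A)$ special primes. By the sieve of Eratosthenes, some integer $t\lea1$ avoids one prescribed class modulo each of them. Choose an optimal zero at each special prime. Three substitutions $X_0\mapsto X_0+tX_i$ make all their first coordinates units. Three substitutions $X_i\mapsto X_i+tX_0$ then make all their coordinates units. Now choose an optimal real zero, and permute the variables so that its largest coordinate comes first. The resulting form is well placed. The change of variables lies in $\mathrm{GL}_4(\ZZ)$ and has entries $\lea1$. After a dyadic subdivision of the heights, Theorem~\ref{thm:height} therefore follows from the next result on letting $\eps_0\to0$.

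\begin{proposition}\label{prop:exceptional}
All but $O(A^{94/5+O(\eps_0)})$ well placed forms with $A/2<|f|\le A$ have a non-zero integral zero of size $O(A^{11/5})$. The constant in the exponent is absolute.
\end{proposition}

\begin{proof}
We attach a window to each $f$, bound the main term from below, and then sum over the windows.

\emph{Step 1: the shape of an optimal zero.} At a place $v$ as above, write
\[
f(1,\xi_v+\eta)=f_1(\eta)+f_2(\eta)+f_3(\eta)
\]
as a sum of homogeneous parts. We claim that
\begin{equation}\label{eq:shape}
|f_2|_p^2\le|f_1|_p\quad\text{if }v=p,\qquad|f_2|^2\ll A|f_1|\quad\text{if }v=\infty.
\end{equation}
Suppose that this fails at $p$. Choose $\eta$ of norm $1$ with $|f_2(\eta)|_p=|f_2|_p$. On the line through $(1,\xi_p)$ and $(0,\eta)$, the form $f$ equals $t(f_1(\eta)s^2+f_2(\eta)st+f_3(\eta)t^2)$. By Hensel's lemma this factors as $bt(t+\gamma s)(s+\gamma't)$, with $|b|_p=|f_2|_p$, $|b\gamma'|_p\le1$ and $|\gamma\gamma'|_p<1$. At the zero of $s+\gamma't$ of norm $1$, the gradient has norm at least $|b|_p/\max\{1,|\gamma'|_p\}\ge|f_2|_p^2$. This contradicts optimality. At the real place, if $|f_2|^2$ exceeds a large multiple of $A|f_1|$, the same factorisation gives a zero with gradient $\gg|f_2|^2/A$. This is again a contradiction.

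\emph{Step 2: the special primes.} Put $\nu=v_p(f_1)$ and $j=\lceil\nu/2\rceil$, so that $p^j\mid f_2$ by \eqref{eq:shape}. If $\nu$ is odd, let $\Omega_p$ be the class of $\xi_p$ modulo $p^j$. If $\nu$ is even, the integral polynomial $p^{-3j}f(1,\xi_p+p^j\eta)$ has a smooth zero modulo $p$. By the Lang--Weil estimate it has $\gg p^2$ of them. We let $\Omega_p$ consist of the corresponding classes $\xi_p+p^j\eta$ modulo $p^{j+1}$. Define the following quantities, where $j\ge1$ in the last two rows.
\[
\begin{array}{c|cccc}
\nu&r_p&h_p&\varphi_p&\delta_p\\\hline
0&p&p&p^{-1}&p^{-6}\\
2j-1&p^{3j-1}&p^j&p^{-3j}&p^{1-12j}\\
2j&p^{3j+1}&p^{j+1}&p^{-3j-1}&p^{-3-12j}
\end{array}
\]
The set $\Omega_p$ is a union of classes modulo $h_p$, of density $\gg\varphi_p$. For $\xi\in\Omega_p$, the polynomial $f(1,\xi+h_p\eta)/r_p$ is integral, and its reduction modulo $p$ has degree exactly one. Hence $f/r_p$ is uniformly distributed in $\ZZ_p$ on $\Omega_p$.

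For given $\nu\ge1$, there are $O(\delta_pr_p^{20})$ possible pairs $(f\bmod r_p,\Omega_p)$. Indeed, there are $p^{3j}$ choices for $\xi_p$ modulo $p^j$. At any representative of this class, the Taylor coefficients of degrees $0,1,2$ are divisible by $p^{\nu+j},p^\nu,p^j$. Also $f_3$ has no smooth zero modulo $p$, by optimality. For large $p$ it is therefore a product of linear forms over $\overline\FF_p$, which leaves a proportion $O(p^{-3})$ of ternary cubics. Altogether we get the factor $p^{-4\nu-4j-3}=\delta_p$.

The same count holds for $\nu=0$ when $f\bmod p\in\cY(\FF_p)$. For the remaining special primes we replace $\delta_p$ by $1$. Their product is $O(A^{32\eps_0})$, so they will cost only a factor $A^{O(\eps_0)}$ below.

\emph{Step 3: the real place.} Choose a power of two $\tau\le1$ with $|f_1|\asymp A\tau^2$. Replace $\xi_\infty$ by a nearby point of a grid in $[-1,1]^3$ whose mesh is a small multiple of $\tau$. By \eqref{eq:shape}, the polynomial $f(1,\xi_\infty+\tau\eta)/(A\tau^3)$ has bounded coefficients. Its gradient is $\gg1$ on the support of $\phi_0$, and it has a zero in the interior of the region where $\phi_0=1$.

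Divide $[-A,A]^{20}$ into cubes of side $A\tau^3$. There are $O(\tau^{-3})$ grid points. At each one, the bounds on the Taylor coefficients of degrees $0,1,2$ are met in a proportion $O(\tau^{3+6+6})$ of the cubes.

\emph{Step 4: the window.} The \emph{type} of $f$ consists of $\tau$, the special primes, and the values of $\nu$ and $\delta_p$ at them. Put
\[
r=\prod r_p,\quad h=\prod h_p,\quad\fr=r\tau^{-3},\quad\varphi=\tau^3\prod\varphi_p,\quad\delta=\tau^{12}\prod\delta_p,
\]
and let $\Omega$ be the intersection of the $\Omega_p$. For a given type there are $\lea\delta\fr^{20}$ choices for $\Omega$, $\xi_\infty$, the class of $f$ modulo $r$ and the cube containing $f$.

We first discard the forms with $\fr>A^{2/5}$. In Lemma~\ref{lem:tail}, define $E_p$ by $\cY(\FF_p)$. Define $E_{p^{3j-1}}$ by the conditions of Step 2 for $\nu=2j-1$, and $E_{p^{3j}}=E_{p^{3j+1}}$ by those for $\nu=2j$. These sets decrease, and we may take $\kappa=3$. The proof of the lemma applies equally with the real place as one further prime. Its sets are the unions of cubes in Step 3, which have modulus $\tau^{-3}$ and density $O(\tau^{12})$. So we discard $O(A^{94/5+O(\eps_0)})$ forms.

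Now put $A'=A/\fr\ge A^{3/5}$. Fix one form $f_0$ with the given data, and put $F_0=f_0/r$. Any form $f$ with the same data satisfies $F:=f/r=F_0+g$, with $g$ integral and $|g|\le A'$. We have $h/\tau\le\fr\le A'^{2/3}$. So these data form a window for the parameter $A'$. The function $\psi(q)=\psi_0(q/X)$ is admissible, since $2A'^{6/5}\le X\le A'^{25/12}$.

By uniform distribution, $S_q(F;\Omega)=0$ if $\gcd(q,r)>1$. Otherwise $S_q(F;\Omega)$ is $S_q$ times the density of $\Omega$. By Step 3 and repeated integration by parts, $J_q(F)$ differs negligibly from a number $J\gg\tau^3$ which does not depend on $q$. Thus, up to a negligible error, $\mathcal M(F)$ is $J\,\mathfrak S(f)$ times the density of $\Omega$. Outside the exceptional set of Proposition~\ref{prop:series}, we conclude that $\varphi\lea\mathcal M(F)$.

\emph{Step 5: summation.} If $f$ has no non-zero integral zero of size $O(A^{11/5})$, then $N(F)=0$. By Proposition~\ref{prop:variance}, the number of remaining forms of a given type with this property is
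\[
\lea\delta\fr^{20}\cdot A'^{20}\varphi^{-2}\big(A'^{-6/5}+hA'^{-22/15}\big)\le A^{94/5}\,\delta\varphi^{-2}\big(\fr^{6/5}+h\fr^{4/5}\big).
\]
Here we used $A^{-4/15}\le\fr^{-2/3}$. Each of the two terms is a product of local factors. The real factor is at most $\tau^{12/5}$. By the table, the factor at $p$ is at most $p^{-11/5}$ in the first row and at most $p^{-9j/5}$ in the other two. So the sum over all types is $O(A^{94/5+O(\eps_0)})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The second assertion follows from Theorem~\ref{thm:height}. For the first, it now suffices to show that
\begin{equation}\label{eq:local}
\#\VV^{\loc}(A)/\#\VV(A)=\varrho^{\loc}+O_\eps(A^{-4/3+\eps}).
\end{equation}
Real solubility is automatic. Let $I_p$ be the set of forms divisible by $p$. For $k\ge2$, let $I_{p^k}$ be the set of forms not divisible by $p$ which have a primitive zero modulo $p^{k-1}$ but none modulo $p^k$. By the Chevalley--Warning theorem, the sets $I_{p^k}$ with $k\ge1$ partition the forms which are divisible by $p$ or insoluble in $\QQ_p$.

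Let $f\in I_{p^k}$ with $n=k-1\ge1$, and let $x$ be a primitive zero modulo $p^n$. The restriction of $f$ to each line through $x$ is irreducible over $\QQ_p$, so its Newton polygon is a single segment. The Taylor coefficients at $x$ of degrees $0,1,2$ are therefore divisible by $p^n$, $p^{\lceil2n/3\rceil}$ and $p^{\lceil n/3\rceil}$. Let $E_{p^k}$ be the set of forms with this property for some $x$, and put $E_p=E_{p^2}$. The property depends only on the projective class of $x$ modulo $p^{\lceil n/3\rceil}$. So $E_{p^k}$ has density
\[
\ll p^{-n-3\lceil2n/3\rceil-3\lceil n/3\rceil}\le p^{-3k}\qquad(k\ge2),
\]
and Lemma~\ref{lem:tail} applies with $\kappa=2$.

Put $I_m=\bigcap_{p^k\|m}I_{p^k}$. On non-zero forms, the indicator function of being primitive and everywhere locally soluble is $\sum_m\pm\mathbf 1_{I_m}$, with the sign given by the number of prime factors of $m$. This sum has $\lea1$ non-zero terms when $|f|\le A$. Indeed, a cone has a rational point, so only primes dividing its content occur. For any other form, the primes modulo which it has a triple point divide a non-zero integer of size $A^{O(1)}$. By Lemma~\ref{lem:tail} we may therefore restrict to $m\le A^{2/3}$, with an error $\lea A^{20-4/3}$. The tail of the corresponding series of densities is $O(A^{-4/3})$.

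By Landau's estimate \cite{Lan}, a ball of radius $u\ge1$ in $\RR^{20}$ with any centre contains $Cu^{20}(1+O(u^{-40/21}))$ integral points, where $C$ is the volume of the unit ball. We apply this to each class modulo $m$ in $I_m$. The total relative error is
\[
\lea\sum_{m\le A^{2/3}}m^{-3}(m/A)^{40/21}\ll A^{-40/21}.
\]
Hence $\#\VV^{\loc}(A)$ equals a constant times $A^{20}$, up to an error $\lea A^{20-4/3}$. The same holds for $\#\VV(A)$, on using the sets $I_p$ alone. This proves \eqref{eq:local}.
\end{proof}

\end{document}
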